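\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The diameter of lattice polytopes beyond zonotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\delta(d,k)$ be the largest diameter of the graph of a lattice polytope in $[0,k]^d$. Deza and Pournin have computed the corresponding quantity for zonotopes, which Deza, Manoussakis, and Onn conjectured to be equal to $\delta(d,k)$. We disprove this conjecture in every dimension $d\geq3$, and give an explicit counterexample in $[0,67]^5$. We also show that $\delta(d,k)$ is within an absolute constant factor of $dk^{d/(d+1)}$ whenever $k\geq d^{3d}$. Hence, for large $k$, zonotopes have the correct exponent but miss the largest diameter by a factor of order $d$.
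\end{abstract}
\maketitle

\section{Introduction}

The diameter of a polytope is the largest distance between two of its vertices, counted in edges. It limits how fast the simplex method can be, and since many polytopes from combinatorial optimization have small integer vertices, much work has gone into the largest diameter $\delta(d,k)$ of a lattice polytope in $[0,k]^d$. Naddef \cite{Naddef} proved that $\delta(d,1)=d$, and Kleinschmidt and Onn \cite{KO} that
\begin{equation}\label{eq.KO}
\delta(d,k)\leq dk.
\end{equation}
This bound was refined by Del Pia and Michini \cite{DPM}, and then to $dk-\lceil2d/3\rceil-(k-3)$ for $k\geq3$ by Deza and Pournin \cite{DP18}. While $\delta(2,k)$ has order $k^{2/3}$ \cite{AZ,Thiele}, these upper bounds are all linear in $k$, and the asymptotic behavior of $\delta(d,k)$ is posed as a problem in \cite{DPM}.

The best lower bounds so far come from zonotopes. Let $\mathbb{P}^d_\circ$ be the set of the primitive points of $\Z^d$ whose first non-zero coordinate is positive. The largest diameter $\delta_z(d,k)$ of a lattice zonotope in $[0,k]^d$ is the largest size of a set $\mathcal{X}\subset\mathbb{P}^d_\circ$ such that
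$$
\kappa(\mathcal{X})=\max_{1\leq i\leq d}\sum_{x\in\mathcal{X}}|x_i|
$$
is at most $k$. Deza, Pournin, and Sukegawa \cite{DPS} showed that, for fixed $d$,
\begin{equation}\label{eq.DPS}
\lim_{k\to\infty}\frac{\delta_z(d,k)}{k^{d/(d+1)}}=\left(\frac{2^{d-1}(d+1)^d}{d!\,\zeta(d)}\right)^{1/(d+1)},
\end{equation}
and the main theorem of Deza and Pournin in \cite{DP} is an exact formula for $\delta_z(d,k)$. According to a conjecture of Deza, Manoussakis, and Onn \cite{DMO}, that formula should also give $\delta(d,k)$. This is true when $k\leq2$ \cite{DPM,Naddef} and for a few small pairs $(d,k)$ \cite{CD,DP18}.

Our main result determines the order of $\delta(d,k)$ in both parameters. Here and below, $C$, $C_1$, $C_2$, and $C_3$ denote absolute constants, as do the constants implied by the $O$ notation.

\begin{thm}\label{thm.main}
For all $d\geq2$ and $k\geq d^{3d}$,
$$
\frac{1}{C}\,d\,k^{d/(d+1)}\leq\delta(d,k)\leq C\,d\,k^{d/(d+1)}.
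$$
\end{thm}

The right-hand side of (\ref{eq.DPS}) is a bounded function of $d$, so the conjecture is wrong by an unbounded factor. It also fails in small dimensions.

\begin{thm}\label{thm.counter}
We have $\delta(5,67)\geq118>\delta_z(5,67)$. Moreover, $\delta(d,k)>\delta_z(d,k)$ for all $d\geq3$ and $k\geq d^{C}$.
\end{thm}

The upper bound extends to every $k$ at a small cost.

\begin{thm}\label{thm.upper}
For all $d\geq2$ and $k\geq1$,
$$
\delta(d,k)\leq C\,d\sqrt{\log d}\;k^{d/(d+1)},
$$
and the factor $\sqrt{\log d}$ can be omitted when $k\geq d^d$.
\end{thm}

We prove Theorem \ref{thm.upper} in Section \ref{sec.upper} by following a random ray in the normal fan. Such paths were used by Dadush and H\"ahnle \cite{DH}, and their length has been bounded in terms of the size of the polytope by Black and Criado \cite{BC}, who obtain $O(dk)$ for random shadows of lattice polytopes, and by Bach, Black, Huiberts, and Kafer \cite{BBHK}. Our gain comes from the fact that the edges of the path are distinct lattice vectors, which we count in Section \ref{sec.count}.

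Theorem \ref{thm.counter} is proven in Section \ref{sec.counter}, and the lower bound of Theorem \ref{thm.main} in Section \ref{sec.lower}. Both rely on stacks of nested polytopes that a path must climb one layer at a time, along edges much longer than the layers are thick. Minkowski sums, concave sequences that force consecutive steps, and digit expansions of a large coordinate also appear in Black's recent lower bound on the \emph{monotone} diameter of lattice polytopes \cite{Black}. In Section \ref{sec.asympt}, we compare $\delta(d,k)$ with $\delta_z(d,k)$ and state what remains open.

\section{Lattice points in the slabs of a cross-polytope}\label{sec.count}

Let $d\geq2$, and let $B(d,p)$ be the set of the points of $\R^d$ with $1$-norm at most $p$. For $r\geq1$, put $V(r)=(9r)^d$. Then
\begin{equation}\label{eq.ball}
\left|B(d,dr)\cap\Z^d\right|\leq e^d\sum_{a\in\Z^d}e^{-\|a\|_1/r}\leq e^d(1+2r)^d\leq V(r).
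\end{equation}
We write $tA$ for the sum $A+\cdots+A$ of $t$ copies of a set $A$. Our first lemma uses the classical technique of compressions (see for instance \cite{BL}).

\begin{lem}\label{lem.sumset}
Let $r\geq2$ and let $A$ be a non-empty subset of $B(d,dr)\cap\Z^d$. There is a real number $j\in[0,d]$ such that $r^j|A|\leq V(r)$ and $|tA|\geq t^{d-j}|A|$ for every positive integer $t$.
\end{lem}
\begin{proof}
Let $\pi_i$ be the operation that, on each line parallel to the $i$th axis, replaces the $n$ points of a set by those whose $i$th coordinate is $0,\ldots,n-1$. Since $|X+Y|\geq|X|+|Y|-1$ for non-empty finite sets of integers, we have $\pi_i(A)+\pi_i(A')\subset\pi_i(A+A')$. Hence $A^\star=\pi_d\cdots\pi_1(A)$ satisfies $|A^\star|=|A|$ and $|tA^\star|\leq|tA|$.

A set fixed by $\pi_l$ remains so after $\pi_i$ is applied. Therefore, $A^\star$ is a subset of $\mathbb{N}^d$ that contains, together with a point $a$, all the lattice points of $\prod_i[0,a_i]$. Among $n$ distinct integers, one has absolute value at least $(n-1)/2$. Thus, an inequality $\sum_lw_l|a_l|\leq dr$ with positive weights that holds on a set still holds after applying $\pi_i$, provided that $w_i$ is halved. It follows that $A^\star\subset B(d,2dr)$.

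Let $j(a)$ be the number of zero coordinates of $a$. Then
$$
\sum_{a\in A^\star}r^{j(a)}\leq e^d\sum_{a\in\mathbb{N}^d}r^{j(a)}e^{-\|a\|_1/(2r)}\leq e^d(3r)^d\leq V(r).
$$
For each $a$ in $A^\star$, the set $tA^\star$ contains the $t^{d-j(a)}$ points $b$ of $\mathbb{N}^d$ such that $\lceil b_i/t\rceil=a_i$ for all $i$. Hence $|tA|\geq\sum_{a\in A^\star}t^{d-j(a)}$. By Jensen's inequality, the average $j$ of $j(a)$ over $A^\star$ has both properties.
\end{proof}

We deduce that a linear form cannot have many well populated scales. Put
$$
\theta(r)=1+\frac{\log d}{\log r}\qquad\mbox{and}\qquad\log_2^+x=\max\{0,\log_2x\}.
$$

\begin{lem}\label{lem.scales}
Let $r\geq2$ and $c\in\R^d$. For $s\in\Z$, let $A_s$ be the set of the lattice points $g$ in $B(d,dr)$ such that $2^s\leq c\cdot g<2^{s+1}$. For every $X>0$,
$$
\sum_{s\in\Z}\min\{|A_s|,X\}\leq20\,\theta(r)X\left(d+2+\log_2^+\frac{V(r)}{X}\right).
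$$
\end{lem}
\begin{proof}
Write $V=V(r)$ and $\theta=\theta(r)$. By (\ref{eq.ball}), we can assume that $X\leq V$. The sum is then $\int_0^XT(y)\,dy$, where $T(y)$ is the number of indices $s$ such that $|A_s|>y$. It therefore suffices to show that $T(y)\leq20\,\theta\Lambda$ when $0<y\leq V$, where $\Lambda=d+\log_2(V/y)$. Let $t=\lfloor T(y)/4\rfloor$. We prove that $t\leq4\theta\Lambda$, and to do so we can assume that $t>d$.

Let $s_0$ be the least index counted by $T(y)$. There are at least $4t$ such indices, so we can pick $s_1,\ldots,s_t$ among them with $s_1\geq s_0+2t$ and $s_{i+1}\geq s_i+2$. Choose $g_i\in A_{s_i}$ for $1\leq i\leq t$. The scalar products with $c$ of the sums of two distinct subsets of $\{g_1,\ldots,g_t\}$ differ by at least $2^{s_1}/3\geq t2^{s_0}$. Those of two points of $tA_{s_0}$ differ by less than $t2^{s_0}$. Hence, the $2^t$ translates of $tA_{s_0}$ by these subset sums are pairwise disjoint. They lie in $B(d,2tdr)$, so by (\ref{eq.ball}) and Lemma \ref{lem.sumset},
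$$
2^t\,t^{d-j}y\leq(2t)^dV
$$
for some $j\in[0,d]$ such that $j\log_2r\leq\Lambda$. Since $\log_2x\leq1+x/2$, we obtain
$$
t\leq\Lambda+j\log_2d+j\log_2\frac{t}{d}\leq\theta\Lambda+d+\frac{t}{2},
$$
and therefore $t\leq4\theta\Lambda$.
\end{proof}

\section{An upper bound on $\delta(d,k)$}\label{sec.upper}

Fix a lattice polytope $P$ in $[0,k]^d$, a vertex $u$ of $P$, and a vector $c$ in the interior of the normal cone of $u$. Denote by $N_F$ the normal cone of a face $F$ and by $x(y)$ the vertex of $P$ that maximizes a generic vector $y$. Let $G$ be a standard Gaussian vector of $\R^d$, with density $\varphi$.

Almost surely, $G$ is orthogonal to no edge of $P$ and the ray $\{G+tc:t\geq0\}$ meets no normal cone of dimension less than $d-1$. The cones that it visits then form a path $\Pi$ from $x(G)$ to $u$. For each edge $e$ of $P$, let $g_e$ be the difference of its vertices, oriented so that $c\cdot g_e\geq0$. If $e$ belongs to $\Pi$, then $c\cdot g_e>0$, $G\cdot g_e<0$, and the ray meets $N_e$ at the time
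\begin{equation}\label{eq.time}
t=\frac{|G\cdot g_e|}{c\cdot g_e}.
\end{equation}
In particular, \emph{the vectors $g_e$ along $\Pi$ are pairwise distinct}. They sum to $u-x(G)$, so
\begin{equation}\label{eq.growth}
\E\sum_{e\in\Pi}|G\cdot g_e|\leq k\,\E\|G\|_1\leq dk.
\end{equation}
By the change of variables $G=y-tc$, the probability that the ray meets $N_e$ before time $t_0$ is
\begin{equation}\label{eq.density}
(c\cdot g_e)\int_0^{t_0}\omega_e(t)\,dt,\qquad\mbox{where}\quad\omega_e(t)=\frac{1}{\|g_e\|_2}\int_{N_e}\varphi(y-tc)\,dy.
\end{equation}

\begin{lem}\label{lem.gauss}
For every $t$, we have $\sum_e\|g_e\|_2^2\,\omega_e(t)\leq dk$, where the sum is over all the edges of $P$.
\end{lem}
\begin{proof}
For each vertex $v$, apply the divergence theorem on $N_v$ to the vector field $y\mapsto\varphi(y-tc)v$. If $e$ joins $v$ to $v'$, then the outer unit normal of $N_v$ along its facet $N_e$ is $(v'-v)/\|g_e\|_2$. Summing over $v$ and using $\nabla\varphi(y)=-\varphi(y)y$ gives
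$$
\sum_e\|g_e\|_2\int_{N_e}\varphi(y-tc)\,dy=\E\left[G\cdot x(G+tc)\right]\leq k\,\E\|G\|_1\leq dk.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
Let $L=k^{1/(d+1)}$, so that $k/L=L^d$. By (\ref{eq.KO}), we can assume that $L\geq81$. Put
$$
r_i=2^iL/9,\qquad\theta=\theta(r_0),\qquad\lambda=L/\sqrt{\theta}.
$$
Then $\theta\leq1+\log_2d$. Since $r_0\geq\sqrt{L}$, we also have $\theta\leq4$ when $k\geq d^d$. The vertex $x(G)$ does not depend on $u$, so it suffices to prove that the expected length of $\Pi$ is $O(d\sqrt{\theta}L^d)$.

By (\ref{eq.growth}), the expected number of edges of $\Pi$ with $|G\cdot g_e|\geq\lambda$ is at most $dk/\lambda=d\sqrt{\theta}L^d$. By (\ref{eq.ball}), at most $L^d$ edges of $\Pi$ satisfy $\|g_e\|_1\leq dr_0$. For $i\geq1$ and $s\in\Z$, let $n_{i,s}$ be the expected number of the remaining edges of $\Pi$ such that
$$
dr_{i-1}<\|g_e\|_1\leq dr_i\qquad\mbox{and}\qquad2^s\leq c\cdot g_e<2^{s+1}.
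$$
These edges satisfy $\|g_e\|_2^2\geq dr_{i-1}^2$ and, by (\ref{eq.time}), they are met before time $\lambda2^{-s}$. Hence, by (\ref{eq.density}) and Lemma \ref{lem.gauss}, $n_{i,s}$ is at most
$$
X_i=\frac{2\lambda k}{r_{i-1}^2}=\frac{648\,L^d}{4^i\sqrt{\theta}}.
$$
As the vectors $g_e$ along $\Pi$ are distinct, $n_{i,s}$ is also at most the size of the set $A_s$ from Lemma \ref{lem.scales} with $r=r_i$. Now $\theta(r_i)\leq\theta$ and $V(r_i)/X_i\leq2^{i(d+2)}\sqrt{\theta}$. That lemma thus gives
$$
\sum_{s\in\Z}n_{i,s}=O(\theta X_i\,id)=O\!\left(i4^{-i}d\sqrt{\theta}L^d\right),
$$
and we conclude by summing over $i$.
\end{proof}

\section{Lattice polytopes whose diameter exceeds $\delta_z(d,k)$}\label{sec.counter}

The diameter of a zonotope is obtained by counting hyperplanes. We replace them by piecewise linear hypersurfaces. Call a \emph{sheet} of a polytope $P\subset\R^d$ a continuous piecewise linear function $\phi:\R^d\to\R$, whose linear pieces have non-zero gradients, such that the support function of $P$ is not differentiable at any zero of $\phi$. These gradients are the \emph{normals} of $\phi$. For instance, $y\mapsto g\cdot y$ is a sheet of the segment $[0,g]$. A sheet of a Minkowski summand of $P$ is a sheet of $P$.

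Two sheets \emph{overlap} when their zero sets have a $(d-1)$-dimensional intersection. In that case, a normal of one is parallel to a normal of the other.

\begin{lem}\label{lem.sheets}
If $P$ has $n$ pairwise non-overlapping sheets, and there are two points at which each of them takes non-zero values of opposite signs, then $P$ has diameter at least $n$.
\end{lem}
\begin{proof}
A sheet has a constant non-zero sign in the interior of the normal cone of each vertex. Perturbing the two points, we obtain two vertices at which all $n$ signs differ. If the sign of a sheet changes along an edge, then this sheet vanishes on the normal cone of the edge, which has dimension $d-1$. Hence, at most one sign changes along each edge.
\end{proof}

Write the points of $\R^d$ as $(c,\tau)$ with $c\in\R^{d-1}$. Consider numbers $z_0<\cdots<z_n$ and continuous piecewise linear functions $h_0,\ldots,h_n$ of $c$. Put $f_j=(h_j-h_{j-1})/(z_j-z_{j-1})$. If $f_1\geq\cdots\geq f_n$, then
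\begin{equation}\label{eq.stack}
\max_{0\leq j\leq n}\{h_j(c)-z_j\tau\}=h_0(c)-z_0\tau+\sum_{j=1}^n(z_j-z_{j-1})\max\{f_j(c)-\tau,0\}.
\end{equation}
Thus, when the support function of a polytope is the sum of such maxima and of a function of $c$ alone, all the functions $f_j(c)-\tau$ are sheets. Two sheets $f(c)-\tau$ and $f'(c)-\tau$ overlap only if $f=f'$ on a non-empty open set.

\begin{lem}\label{lem.567}
We have $\delta(5,67)\geq118$ and $\delta_z(5,67)\leq117$.
\end{lem}
\begin{proof}
The set $\mathbb{P}^5_\circ$ has $5$, $20$, and $80$ points of $1$-norm $1$, $2$, and $3$, respectively. The norms of these $105$ points sum to $285$. The norms of any $118$ points of $\mathbb{P}^5_\circ$ therefore sum to at least $285+13\cdot4=337>5\cdot67$, which proves the second inequality.

Let $Z$ be the zonotope generated by these $105$ points and by the seven points
$$
(1,\pm1,\pm1,1,0),\quad(1,1,0,2,0),\quad(1,0,1,2,0),\quad(0,1,1,2,0).
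$$
The first $105$ generators contribute $57$ to the width of $Z$ along each axis, so these widths are $(63,63,63,67,57)$. Let $Q$ be the convex hull of the points
$$
(0,0,0,0,\pm5),\ \ (\pm1,\pm1,\pm1,0,\pm4),\ \ (\pm2,\pm2,0,0,\pm3),\ \ (\pm2,\pm2,\pm2,0,0)
$$
and of those obtained from them by permuting the first three coordinates. The widths of $Q$ are $(4,4,4,0,10)$, so a lattice translate of $Z+Q$ lies in $[0,67]^5$.

Let $\alpha\geq\beta\geq\gamma$ be the numbers $|c_1|$, $|c_2|$, $|c_3|$ in order. The support function of $Q$ is of the form (\ref{eq.stack}), with $(z_0,\ldots,z_6)=(-5,-4,-3,0,3,4,5)$ and
$$
f_1=-f_6=\alpha+\beta+\gamma,\qquad f_2=-f_5=\alpha+\beta-\gamma,\qquad f_3=-f_4=2\gamma/3.
$$
Since $f_1>\cdots>f_6$ when $\gamma>0$, we obtain six pairwise non-overlapping sheets. Their normals are parallel to $(\pm1,\pm1,\pm1,0,1)$ or to $\pm2e_i+3e_5$ with $i\leq3$, where $e_1,\ldots,e_5$ is the standard basis. These vectors are primitive, have $1$-norm at least $4$, and have a zero fourth coordinate. Hence, none is parallel to a generator of $Z$, and $Z+Q$ has $112+6$ pairwise non-overlapping sheets. Apply Lemma \ref{lem.sheets} to a generic point close to $e_5$ and to its opposite.
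\end{proof}

To build taller stacks, we alternate between two polygons inscribed in a parabola. For $j\in\mathbb{N}$, $y\in\R$, and $\rho>0$, let
$$
\psi_j(y,\rho)=2j\rho+\max\{2ay-a^2\rho:a\in\Z,\ a\equiv j\bmod2\},
$$
and let $\psi_j(0,0)=0$. Since $2ay-a^2\rho=y^2/\rho-\rho(a-y/\rho)^2$, a maximizer $a$ satisfies $|a-y/\rho|\leq1$. The nearest integer of the other parity is at distance $1-|a-y/\rho|$ from $y/\rho$. Hence, for $j\geq1$ and some $\eta\in\{-1,1\}$,
\begin{equation}\label{eq.twist}
\psi_j-\psi_{j-1}=3\rho-2|y-a\rho|=(3-2\eta a)\rho+2\eta y,
\end{equation}
and this difference lies in $[\rho,3\rho]$.

\begin{lem}\label{lem.3d}
Let $n=101$. For every large enough $p$, there is a lattice polytope in $\R^3$ of width at most $10np$ along each axis that has $n^2$ pairwise non-overlapping sheets $f_j(c)-\tau$ with $f_j(0)=0$, none of whose normals is parallel to a non-zero lattice point of $B(3,p)$.
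\end{lem}
\begin{proof}
Choose an odd integer $\gamma$ such that $p/2<n\gamma\leq p$. Put $\rho=\gamma(|c_1|+|c_2|)$ and $z_j=4+\cdots+4^j$, with $z_0=0$. Consider the function
$$
(n+1)^2\rho+\max_{0\leq j\leq n^2}\{\psi_j(n\gamma c_1,\rho)-z_j\tau\}.
$$
As $|n\gamma c_1|\leq n\rho$, only the integers $a$ with $|a|\leq n+1$ matter in $\psi_j$. For them, $b=(n+1)^2-a^2+2j$ is non-negative. Our function is therefore the support function of the convex hull of the lattice points $(2an\gamma\pm b\gamma,\pm b\gamma,-z_j)$. Since $|2an|+b\leq3n^2+(n+1)^2\leq5n^2$, and since the $z_j$ do not depend on $p$, the widths are at most $10np$ when $p$ is large.

By (\ref{eq.twist}), the functions $f_j=(\psi_j-\psi_{j-1})/4^j$ strictly decrease with $j$ when $c\neq0$. They give $n^2$ pairwise non-overlapping sheets whose normals are parallel to vectors
$$
(2\eta n\gamma\pm\beta\gamma,\ \pm\beta\gamma,\ -4^j),\qquad\mbox{where}\quad\beta=3-2\eta a.
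$$
Such a vector is primitive because $\beta\gamma$ is odd, and its $1$-norm is at least $2n\gamma>p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.counter}]
In view of Lemma \ref{lem.567}, only the second assertion remains. The cyclic shift of the coordinates acts on $\mathbb{P}^d_\circ$, whose points we regard up to sign. Each orbit has at most $d$ points, and the sum of $|x_i|$ over an orbit does not depend on $i$. List the orbits by non-decreasing $1$-norm. Let $\mathcal{X}$ be the union of the longest initial part of this list with $\kappa(\mathcal{X})\leq k$. Let $\mathcal{O}$ be the next orbit and $p$ the $1$-norm of its points.

The norms of the points of $\mathcal{X}\cup\mathcal{O}$ sum to more than $dk$, and no subset of $\mathbb{P}^d_\circ$ of the same size has a smaller sum. Hence $\delta_z(d,k)<|\mathcal{X}|+d$. Moreover,
$$
k<\kappa(\mathcal{X}\cup\mathcal{O})\leq p(2d+1)^p\leq d^{3p}.
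$$
Thus $p>C/3$ when $k\geq d^C$, and we can assume that $p$ is large.

Let $n=101$. Remove from $\mathcal{X}$ the orbit of $qe_1+e_2$ for $20n$ integers $q$ between $p/2$ and $p-2$. The remaining points generate a zonotope $Z$ of width at most $k-10np$ along each axis, with more than $\delta_z(d,k)-2021d$ generators. Add to $Z$ a copy of the polytope from Lemma \ref{lem.3d} in each of $\lfloor d/3\rfloor$ disjoint triples of coordinates. A lattice translate of this Minkowski sum lies in $[0,k]^d$.

The copies provide at least $n^2d/5>2021d$ sheets, which overlap neither one another nor those of the generators of $Z$. Apply Lemma \ref{lem.sheets} to a generic point whose last coordinate in each triple is much larger than the absolute values of the other two, and to its opposite.
\end{proof}

\section{A lower bound on $\delta(d,k)$}\label{sec.lower}

We now sum many stacks, each with about $d$ layers. Throughout the section, $d\geq3$ and $m=d-1$. Let $q$ be the least integer such that $4^q\geq4m$, so that $8\leq4^q<16m$. Let $\gamma$ be a positive multiple of $4^q$ and put $L=m\gamma$.

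The heights of the layers grow exponentially. To fit them in a hypercube, we work with the lattice and the norm
$$
\Gamma=\{(x,z)\in\R^m\times\Z:x_i-4^{-i}z\in\Z\mbox{ for all }i\},\quad\|(x,z)\|=\max\{\|x\|_\infty,4^{-m}|z|\}.
$$
The invertible linear map
$$
T(x,z)=(4x_1,\ 4x_2-x_1,\ \ldots,\ 4x_m-x_{m-1},\ 4^{-m}z-x_m)
$$
sends $\Gamma$ into $\Z^d$ and satisfies $\|T(x,z)\|_\infty\leq5\|(x,z)\|$.

We build one polytope for each $t\in\{L+1,\ldots,2L\}^d$. For $1\leq i\leq m$ and $0\leq\ell\leq q$, let $s_{i,\ell}=\lceil t_i/4^\ell\rceil$, so that $1\leq s_{i,\ell}\leq2L/4^\ell$. For $c\in\R^m$, put
\begin{equation}\label{eq.Y}
\rho=\gamma\|c\|_1\qquad\mbox{and}\qquad Y_i=\min_{0\leq\ell\leq q}\left\{s_{i,\ell}|c_i|+(1-2^{-\ell})\rho\right\}.
\end{equation}
The vector $Y=(Y_1,\ldots,Y_m)$ damps the large coordinates of $c$, while its slopes retain most of the information in $t$. Taking $\ell=q$ shows that $0\leq Y_i\leq2\rho$. If the minimum is attained at $\ell_i\geq1$, then comparing with $\ell_i-1$ gives $2^{-\ell_i}\rho\leq8L|c_i|/4^{\ell_i}$, whence $2\ell_i\leq2^{\ell_i}\leq8m|c_i|/\|c\|_1$ when $c\neq0$. Thus, for $c\neq0$, any minimizers satisfy
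\begin{equation}\label{eq.levels}
\ell_1+\cdots+\ell_m\leq4m.
\end{equation}

For $0\leq j\leq m$, let $z_j=t_d(4+\cdots+4^j)$, with $z_0=0$, and let $\xi_j\in[0,1)^m$ be such that $(\xi_j,-z_j)\in\Gamma$. Let $\mathcal{E}$ be the set of the $N=2^{m-1}$ vectors $\eps\in\{-1,1\}^m$ with $\eps_1=1$, and note that $\sum_{\eps\in\mathcal{E}}\eps\eps^{\mathsf{T}}=NI$. Define
$$
H_t(c,\tau)=46NL\|c\|_1-6N\sum_{i=1}^mY_i+\sum_{\eps\in\mathcal{E}}\max_{0\leq j\leq m}\left\{\psi_j(\eps\cdot Y,\rho)+\xi_j\cdot c-z_j\tau\right\}.
$$

\begin{lem}\label{lem.convex}
The function $H_t$ is the support function of a polytope $Q_t$ whose vertices belong to $\Gamma$ and have norm at most $49NL$.
\end{lem}
\begin{proof}
Assume that $c\neq0$. The last sum in $H_t$ is a maximum over the families of integers $(a_\eps,j_\eps)_{\eps\in\mathcal{E}}$ with $0\leq j_\eps\leq m$ and $a_\eps\equiv j_\eps\bmod2$. Put $X=2\sum_\eps a_\eps\eps$, and call a family \emph{admissible} when
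$$
\|X\|_\infty\leq6N\qquad\mbox{and}\qquad\sum_\eps a_\eps^2\leq10Nm.
$$
A maximizing family is admissible. Indeed, it satisfies $|a_\eps-\eps\cdot Y/\rho|\leq1$, so $|X_i-2NY_i/\rho|\leq2N$ and $\sum_\eps a_\eps^2\leq2N\|Y\|_2^2/\rho^2+2N\leq10Nm$. We can therefore restrict the maximum to the admissible families, a finite set that does not depend on $(c,\tau)$.

For an admissible family, the total coefficient $X_i-6N$ of $Y_i$ is not positive, so the minimum in (\ref{eq.Y}) turns into a maximum. Hence $H_t$ is the maximum, over the admissible families and over all $(\ell_1,\ldots,\ell_m)\in\{0,\ldots,q\}^m$, of
$$
\sum_{i=1}^mx_i|c_i|+\sum_\eps(\xi_{j_\eps}\cdot c-z_{j_\eps}\tau),
$$
where $x_i$ is the integer
$$
46NL-(6N-X_i)s_{i,\ell_i}-\gamma\sum_{l=1}^m(6N-X_l)(1-2^{-\ell_l})-\gamma\sum_\eps a_\eps^2+2\gamma\sum_\eps j_\eps.
$$
The three subtracted terms are non-negative and at most $24NL$, $12NL$, and $10NL$, while the last term lies in $[0,2NL]$. Thus $0\leq x_i\leq48NL$. It follows that $H_t$ is the support function of the convex hull of the points
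$$
(\pm x_1,\ldots,\pm x_m,0)+\sum_\eps(\xi_{j_\eps},-z_{j_\eps}),
$$
and by continuity, this also holds when $c=0$. These points belong to $\Gamma$. As $z_m\leq3L4^m$, their norm is at most $49NL$.
\end{proof}

For $\eps\in\mathcal{E}$ and $1\leq j\leq m$, put
$$
f_{\eps,j}(c)=\frac{\psi_j(\eps\cdot Y,\rho)-\psi_{j-1}(\eps\cdot Y,\rho)+(\xi_j-\xi_{j-1})\cdot c}{4^jt_d}.
$$

\begin{lem}\label{lem.normals}
The $Nm$ functions $4^jt_d(f_{\eps,j}(c)-\tau)$ are pairwise non-overlapping sheets of $Q_t$. Their normals belong to $\Gamma$ and have norm at most $14L$. Any given vector is such a normal for at most $C_1^d$ values of $t$.
\end{lem}
\begin{proof}
We have $|(\xi_j-\xi_{j-1})\cdot c|\leq\|c\|_1\leq\rho/8$. By (\ref{eq.twist}), the numerator of $f_{\eps,j}$ lies between $7\rho/8$ and $25\rho/8$. Since $25/7<4$, we obtain $f_{\eps,j}>f_{\eps',j'}$ whenever $j<j'$ and $c\neq0$. By (\ref{eq.stack}), our functions are sheets, and two of them with different indices $j$ do not overlap.

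Every non-empty open subset of $\R^m$ contains another one on which the signs $\sigma_i$ of the $c_i$, the minimizers $\ell_i$ in (\ref{eq.Y}), and the numbers $a$ and $\eta$ in (\ref{eq.twist}) can be chosen constant. There, the normal is $(\nu,0)+(\xi_j-\xi_{j-1},-4^jt_d)$, where
\begin{equation}\label{eq.normal}
\nu_i=\sigma_i(2\eta\eps_is_{i,\ell_i}+b),\qquad b=\gamma\Big(3-2\eta a+2\eta\sum_{l=1}^m\eps_l(1-2^{-\ell_l})\Big).
\end{equation}
This normal belongs to $\Gamma$. As $|a|\leq2m+1$, we have $|b|\leq(6m+5)\gamma\leq9L$, so its norm is at most $14L$.

Suppose that $f_{\eps,j}=f_{\eps',j}$ on a non-empty open set. Using the same $\ell_i$ for both functions, (\ref{eq.normal}) gives $2s_{i,\ell_i}(\eta\eps_i-\eta'\eps'_i)=b'-b$ for all $i$. Hence $\eta\eps$ and $\eta'\eps'$ agree either in every coordinate or in none. Thus $\eps=\pm\eps'$, and $\eps=\eps'$ by the definition of $\mathcal{E}$.

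Finally, call $(\eps,j,a,\eta,\sigma,\ell_1,\ldots,\ell_m)$ the type of the normal. By (\ref{eq.levels}), there are at most $Nm(4m+3)2^{m+1}\binom{5m}{m}$ types. A normal and its type determine $t_d$, hence $\xi_j-\xi_{j-1}$, and hence every $s_{i,\ell_i}$ by (\ref{eq.normal}). This leaves at most $\prod_i4^{\ell_i}\leq4^{4m}$ values of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The upper bound follows from Theorem \ref{thm.upper}, and the lower bound for $d=2$ from (\ref{eq.DPS}). Assume that $d\geq3$.

Join two distinct parameters $t$ and $t'$ by an edge when one of the normals given by Lemma \ref{lem.normals} for $Q_t$ is parallel to one of those for $Q_{t'}$. The images by $T$ of two such normals are integer multiples $ag$ and $bg$ of a primitive point $g$, and they lie in $[-70L,70L]^d$. Sorting these pairs by $i=\max\{|a|,|b|\}$ shows that their number is at most
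$$
\sum_{i=1}^{70L}8i\left(\frac{210L}{i}\right)^d\leq14(210L)^d.
$$
By Lemma \ref{lem.normals}, our graph has at most $14C_1^{2d}(210L)^d$ edges. It has $L^d$ vertices. By Tur\'an's theorem, a graph with $n$ vertices and average degree $D$ has an independent set of size at least $n/(D+1)$. Ours therefore has one of size at least $(L/C_2)^d$, for some $C_2\geq1$.

Now let $L$ be the least multiple of $m4^q$ such that $L\geq C_2k^{1/(d+1)}$. Since $m4^q<16d^2$ and $k^{1/(d+1)}\geq d^2$, we have $L\leq C_3k^{1/(d+1)}$. Put $M=\lfloor k/(500NL)\rfloor$. If $M=0$, then $d^{2d}\leq k^{d/(d+1)}<500C_32^d$. This happens for finitely many pairs $(d,k)$, which are covered by increasing $C$, so we assume that $M\geq1$.

As $M\leq k^{d/(d+1)}\leq(L/C_2)^d$, the graph has an independent set of size $M$. Let $P$ be the Minkowski sum of the corresponding polytopes $Q_t$. By Lemma \ref{lem.convex}, $T(P)$ is a lattice polytope of width at most $490NLM\leq k$ along each axis. Moreover, $P$ has $MNm$ pairwise non-overlapping sheets, all negative at $(0,1)$ and positive at $(0,-1)$. Since $P$ and $T(P)$ have the same graph, Lemma \ref{lem.sheets} gives
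$$
\delta(d,k)\geq MNm\geq\frac{mk}{1000L}\geq\frac{d\,k^{d/(d+1)}}{2000\,C_3}.\qedhere
$$
\end{proof}

\section{Asymptotic comparison with zonotopes}\label{sec.asympt}

By Stirling's formula, the right-hand side of (\ref{eq.DPS}) tends to $2e$ as $d$ goes to infinity. Theorem \ref{thm.main} therefore has the following consequence.

\begin{cor}
For every $d\geq2$,
$$
\frac{d}{C}\leq\liminf_{k\to\infty}\frac{\delta(d,k)}{\delta_z(d,k)}\leq\limsup_{k\to\infty}\frac{\delta(d,k)}{\delta_z(d,k)}\leq Cd.
$$
\end{cor}

Two questions about smaller values of $k$ are not settled here. First, we do not know whether Theorem \ref{thm.main} holds without the assumption $k\geq d^{3d}$. Second, the inequality $\delta(d,k)\leq\lfloor(k+1)d/2\rfloor$ is also conjectured in \cite{DMO}. Our polytopes do not violate it, and Theorem \ref{thm.upper} proves it when $k\geq(2C\sqrt{\log d})^{d+1}$, but it remains open in general.

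\end{document}
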